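\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,natbib}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bV}{\mathbf{V}}

\title{Using reference populations to characterise the parameters\\ that admit doubly robust estimators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Whether a parameter has a doubly robust estimator can depend on how the nuisance parameters are chosen, so that a negative result for one parametrisation leaves all others open. We settle the existence question for averages of a function of conditional moments given a continuous covariate. A doubly robust estimator exists if and only if this function is a generalised eigenvalue of a matrix of conditional means, with left and right eigenvectors determined by the two nuisance parameters. The function must therefore be algebraic, which rules out the average log risk ratio and log odds ratio. For real-valued nuisance parameters, a comparison with reference levels shows that every non-trivial doubly robust problem is a two-by-two odds ratio model. This leaves exactly two families of parameters, one known and one new. We also show that, in generalised partially linear models with a binary exposure, the identity, log and logit are the only links that permit doubly robust estimation. The new family is illustrated with the joint distribution of potential outcomes in a randomised trial.
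\end{abstract}

\section{Introduction}

An estimator is doubly robust if it is consistent whenever one of two working models is correct. Following \citet{rrz} and \citet{srr}, such estimators have become a standard tool in causal inference and missing data analysis. Their bias is typically a product of two estimation errors, which also makes them well suited to use with machine learning \citep{dml}.

For many parameters, however, no doubly robust estimator is known. \citet{rr} raised the question of when one exists, and gave a partial answer. The partially linear logistic model shows why a full answer is difficult. Robins and Rotnitzky found that this model admits no doubly robust estimator based on the outcome regression and the propensity score. Yet one becomes available once the propensity score is replaced by the law of the exposure in a \textit{reference population}, the non-cases \citep{chen,trr}. It is natural to ask whether a further change of parametrisation could rescue the probit model, or any other problem that has so far resisted.

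The existing general theory starts from a chosen parametrisation. Convexity of the model supplies sufficient conditions \citep{rr,vdlr}. \citet{hoif} described a large class of doubly robust parameters, which was extended by \citet{rsr} and \citet{ghassami}. \citet{lr} and \citet{ying} characterised when a given estimating function is doubly robust. \citet{bkw} and \citet{js} obtained minimax lower bounds in terms of the errors in specified nuisance parameters. To our knowledge, none of this work lists the parameters that admit a doubly robust estimator, or excludes one across parametrisations.

Our question is motivated in part by an idea of \citet{dukes}. They learn the bias of an invalid instrument in a reference population. They then gain additional robustness by describing a joint density through two conditional laws at reference levels and an odds ratio that is common to both, building on \citet{chen} and \citet{trr}. One of our arguments resembles this construction in reverse. Given any doubly robust problem with two real-valued nuisance parameters, we fix two reference levels for each, and expand the estimating function in the four functions obtained at these levels. The odds ratio of the four coefficients can be computed from either nuisance parameter alone, and so it is constant. It follows that the odds ratio construction is essentially the only source of double robustness in such problems.

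In what follows, we first show that an average of a function of conditional moments has a doubly robust estimator if and only if the one-step estimator is doubly robust. We next identify these parameters as averages of eigenvalues, for nuisance parameters of any finite dimension. In the real-valued case we list them explicitly. The list consists of the class of \citet{hoif} and one further family. The same argument determines the links that allow doubly robust estimation of a regression coefficient. All of our negative results apply to arbitrary estimators.

\section{Existence}

\subsection{Estimation in a union model}

Suppose that we observe $n$ i.i.d.\ copies of $(L,W)$. Here $L$ is a vector of baseline covariates and $W$ contains the remaining variables, such as an exposure and an outcome. Let $T=T(W)\in\R^k$ be a known statistic, and write $\mu(L)=E(T\mid L)$. When $W$ is categorical, $T$ can be chosen so that $\mu(L)$ encodes the whole conditional law.

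\begin{assumption}Continuous covariate and convex model:\label{a:model}
the law of $L$ is fixed and has no atoms. The conditional law of $W$ given $L$ is restricted only to lie in a convex class $\mathcal Q$, whose members give $T$ a finite variance. The means of $T$ under the members of $\mathcal Q$ form an open set $\D\subseteq\R^k$.
\end{assumption}

Let $m:\D\to\R$, $a:\D\to\R^{d_a}$ and $b:\D\to\R^{d_b}$ be twice continuously differentiable, with $d_a,d_b\ge1$. Our main target is the \textit{average}
\[
\psi=E[m\{\mu(L)\}].
\]
We will also consider the semiparametric model in which $m\{\mu(L)\}=\psi$ with probability 1, and we then call $\psi$ a \textit{common value}. The nuisance parameters are the functions $a\{\mu(L)\}$ and $b\{\mu(L)\}$.

\begin{example}\label{ex:ate}
Let $A$ be a binary exposure and $Y$ an outcome. Write $\pi=P(A=1\mid L)$ and $p_j=E(Y\mid A=j,L)$. For $T=(A,AY,(1-A)Y)$ we have $\mu=(\pi,\pi p_1,(1-\pi)p_0)$. The choice $m=p_1$ gives the adjusted mean under exposure, for which the usual nuisance parameters are $a=p_1$ and $b=\pi$.
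\end{example}

\begin{example}\label{ex:glm}
With the same notation, the generalised partially linear model
\begin{equation}\label{eq:glm}
E(Y\mid A,L)=\Phi\{\psi A+g(L)\},\qquad g\text{ unrestricted},
\end{equation}
states that $\psi$ is the common value of $m=\Phi^{-1}(p_1)-\Phi^{-1}(p_0)$.
\end{example}

Two working models offer two separate chances of being correct only if neither constrains the other. We use a local and a global form of this requirement.

\begin{assumption}Local variation independence:\label{a:local}
the Jacobian of $(a,b)$ has full row rank throughout $\D$. For a common value, this is required of $(m,a,b)$.
\end{assumption}

\begin{assumption}Global variation independence:\label{a:global}
the range of $(a,b)$ is a product set $\mathcal A\times\mathcal B$.
\end{assumption}

Fix a compact set $\mathcal K\subset\D$, a constant $B$, and a measurable working function $\mu^*(L)$ with values in $\mathcal K$. The \textit{union model} $\mathcal M$ contains those laws in the model for which $\mu(L)\in\mathcal K$, $E\|T\|^2\le B$, and
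\[
a\{\mu(L)\}=a\{\mu^*(L)\}\text{ almost surely}
\qquad\text{or}\qquad
b\{\mu(L)\}=b\{\mu^*(L)\}\text{ almost surely}.
\]

\begin{definition}\label{def:dr}
The parameter $\psi$ is doubly robust for $(a,b)$ if, for every choice of $\mathcal K$, $B$ and $\mu^*$, there are estimators $\hat\psi_n$ such that, for all $\delta>0$,
\[
\sup_{P\in\mathcal M}P\{|\hat\psi_n-\psi(P)|\ge\delta\}\to0.
\]
\end{definition}

\begin{remark}
The definition asks only for consistency, and the estimator may use the law of $L$. Uniformity cannot be dropped, since nonparametric regression gives pointwise consistency without any working model; see \citet{ritov}. Our negative results use constant working functions. They therefore extend to any pair of parametric working models that contain the constants.
\end{remark}

\subsection{A necessary and sufficient condition}

Define the first-order remainder
\[
R(\mu^*,\mu)=m(\mu^*)+\nabla m(\mu^*)^\top(\mu-\mu^*)-m(\mu).
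\]
The one-step estimator of an average is
\begin{equation}\label{eq:onestep}
\hat\psi_{OS}=\frac1n\sum_{i=1}^n\Big[m\{\mu^*(L_i)\}+\nabla m\{\mu^*(L_i)\}^\top\{T_i-\mu^*(L_i)\}\Big],
\end{equation}
and its bias is $E[R\{\mu^*(L),\mu(L)\}]$. Consider the condition
\begin{equation}\label{eq:tangent}
R(\mu^*,\mu)=0\quad\text{whenever}\quad a(\mu)=a(\mu^*)\ \text{ or }\ b(\mu)=b(\mu^*).
\end{equation}

\begin{theorem}\label{th:exist}
Under Assumptions \ref{a:model} and \ref{a:local}, an average is doubly robust for $(a,b)$ if and only if \eqref{eq:tangent} holds. In that case $\hat\psi_{OS}$ is unbiased and uniformly root-$n$ consistent in every union model. If a common value is doubly robust for $(a,b)$, then \eqref{eq:tangent} holds for all pairs with $m(\mu)=m(\mu^*)$.

When the relevant condition fails, there are a union model $\mathcal M$ and a $\delta>0$ such that, for every $n$ and every estimator,
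\[
\sup_{P\in\mathcal M}P\{|\hat\psi_n-\psi(P)|\ge\delta\}\ge1/2.
\]
\end{theorem}

See Appendix \ref{p:exist} for the proof. We mix two sub-populations in which the first working model is correct, and tune one of them until the second working model is correct for the mixture. Fine mixing over $L$ cannot be detected from the data, a device that we borrow from \citet{ritov}. Conditions close to \eqref{eq:tangent} are familiar for estimating functions \citep{rr,lr,ying}. The content of the theorem is that no other kind of estimator can avoid them.

\begin{corollary}\label{cor:rate}
Under Assumptions \ref{a:model} and \ref{a:local}, suppose that an average is doubly robust for $(a,b)$.
\begin{enumerate}
\item[(i)] For each compact $\mathcal K\subset\D$ there is a constant $c$ such that
\[
|R(\mu^*,\mu)|\le c\,\|a(\mu^*)-a(\mu)\|\,\|b(\mu^*)-b(\mu)\|\qquad(\mu^*,\mu\in\mathcal K).
\]
\item[(ii)] At every point, the Hessian of $m$ has equal numbers of positive and negative eigenvalues.
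\end{enumerate}
\end{corollary}

The proof is in Appendix \ref{p:rate}. By part (i), robustness to misspecification always brings with it a bias of product form. Part (ii) makes no reference to $(a,b)$, and so it can exclude all parametrisations at once. For instance, the second moment of the conditional treatment effect has $m=(p_1-p_0)^2$, whose Hessian has rank one where $p_1=p_0$. It is therefore never doubly robust.

\section{Representation and estimation}

\subsection{Nuisance parameters of any dimension}

We now describe the solutions of \eqref{eq:tangent}. Let $\bS$ be a matrix whose entries are affine functions of $T$, and let $\bM(\mu)$ be its mean when $T$ has mean $\mu$. Let $\bC$ be a constant matrix of the same size, which need not be square.

\begin{theorem}\label{th:eigen}
Under Assumptions \ref{a:model}--\ref{a:global}, an average is doubly robust for $(a,b)$ if and only if there are matrices $\bS$ and $\bC$ as above, and vector-valued functions $x$ on $\mathcal A$ and $y$ on $\mathcal B$, such that $x(a)^\top\bC y(b)\neq0$ on $\mathcal A\times\mathcal B$ and, for all $\mu\in\D$,
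\begin{equation}\label{eq:eigen}
x\{a(\mu)\}^\top\{\bM(\mu)-m(\mu)\bC\}=0,
\qquad
\{\bM(\mu)-m(\mu)\bC\}\,y\{b(\mu)\}=0.
\end{equation}
\end{theorem}

Appendix \ref{p:eigen} contains the proof. Thus $m$ is a generalised eigenvalue, and the nuisance parameters determine its left and right eigenvectors. Write $x^*$ and $y^*$ for the working eigenvectors, and $\bV=\bM(\mu)-m(\mu)\bC$. The summand in \eqref{eq:onestep} and its conditional bias are then
\begin{equation}\label{eq:rayleigh}
\frac{x^{*\top}\bS\,y^*}{x^{*\top}\bC\,y^*}
\qquad\text{and}\qquad
\frac{(x^*-x)^\top\bV\,(y^*-y)}{x^{*\top}\bC\,y^*}.
\end{equation}
The first expression is a two-sided Rayleigh quotient, whose product-form error is well known in numerical analysis \citep{parlett}. Theorem \ref{th:eigen} says that every doubly robust average can be estimated in this way.

\begin{corollary}\label{cor:alg}
Under Assumptions \ref{a:model} and \ref{a:local}, suppose that an average is doubly robust for some $(a,b)$. Then every point of $\D$ has a neighbourhood on which $f\{\mu,m(\mu)\}=0$ for some non-zero polynomial $f$.
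\end{corollary}

This is shown in Appendix \ref{p:alg}. The logarithm of a non-constant rational function satisfies no such equation. Hence the averages of the conditional log risk ratio and of the conditional log odds ratio are not doubly robust for any $(a,b)$. This remains true however many further moments are added to $T$.

\subsection{Reference levels and the odds ratio}

In many applications each nuisance parameter is a real-valued function of $L$. The solutions can then be listed. We index rows and columns by 0 and 1, and we set aside the case of affine $m$, for which no working model is needed.

\begin{theorem}\label{th:two}
Suppose that Assumptions \ref{a:model}--\ref{a:global} hold, that $a$ and $b$ are real-valued, and that $m$ is not affine. The average is doubly robust for $(a,b)$ if and only if the representation in Theorem \ref{th:eigen} holds with $2\times2$ matrices. The representation can then be chosen so that the directions of $x$ and $y$ determine $a$ and $b$, and exactly one of the following holds.
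\begin{enumerate}
\item[(i)] $\bC=\mathrm{diag}(1,0)$, the entry $M_{11}$ does not vanish on $\D$, and
\[
m=M_{00}-\frac{M_{01}M_{10}}{M_{11}},\qquad
x=\Big(1,-\frac{M_{01}}{M_{11}}\Big)^\top,\qquad
y=\Big(1,-\frac{M_{10}}{M_{11}}\Big)^\top.
\]
\item[(ii)] $\bC$ is the identity matrix, $m$ is not a rational function of $\mu$, and
\[
m=\tfrac12\Big[M_{00}+M_{11}\pm\{(M_{00}-M_{11})^2+4M_{01}M_{10}\}^{1/2}\Big].
\]
\end{enumerate}
\end{theorem}

The proof, in Appendix \ref{p:two}, is the reference-level argument outlined in the introduction. Both cases satisfy $V_{00}V_{11}=V_{01}V_{10}$. In words, $m(\mu)$ is a value at which a two-by-two table of conditional means has odds ratio one. The nuisance parameters are the ratios between its rows and between its columns, and each can be read off at a reference level of the other index.

In case (i), write $x=(1,\tilde a)^\top$ and $y=(1,\tilde b)^\top$. The estimating function in \eqref{eq:rayleigh} becomes
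\[
S_{00}+\tilde aS_{10}+\tilde bS_{01}+\tilde a\tilde bS_{11},
\]
which is the form that defines the class of \citet{hoif}. Example \ref{ex:ate} has $S_{00}=0$, $S_{01}=-AY$, $S_{10}=1$ and $S_{11}=A$. The parameters in case (ii) lie outside this class, and to our knowledge their double robustness has not been noticed before. Section \ref{s:app} gives an example.

\begin{remark}
Geometrically, the graph of $m$ is ruled by two families of flats. The classical analogue is that a doubly ruled surface in three dimensions is a plane or a quadric \citep{hilbert}. We give a direct proof that applies in any dimension and also recovers the nuisance parameters.
\end{remark}

\subsection{Link functions}

The same argument applies to each level set of $m$ in a model with a common value. We use it for model \eqref{eq:glm}, with $T$ as in Example \ref{ex:ate} and with $\D$ given by $0<\pi<1$ and $p_0,p_1\in\Phi(\R)$.

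\begin{theorem}\label{th:link}
Suppose that Assumption \ref{a:model} holds, and that $\Phi$ is three times continuously differentiable on $\R$ with $\Phi'>0$. The coefficient $\psi$ in \eqref{eq:glm} is doubly robust for some $(a,b)$ satisfying Assumption \ref{a:local} if and only if
\[
\Phi(\eta)=\alpha_0+\alpha_1\Phi_0(\alpha_2+\alpha_3\eta)
\]
for constants $\alpha_0,\dots,\alpha_3$, where $\Phi_0(\eta)$ is one of $\eta$, $e^\eta$ and $e^\eta/(1+e^\eta)$.
\end{theorem}

A proof can be found in Appendix \ref{p:link}. The three positive cases are known \citep{rmn,rr,trr}, and our contribution is the converse. In particular, the probit and complementary log-log models admit no doubly robust estimator. Neither nuisance parameter is required to be the outcome regression. For a binary outcome, $\mu(L)$ is the whole conditional law, so the theorem covers all smooth, variation independent parametrisations of that law.

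\section{An application to joint potential outcomes}\label{s:app}

Consider a trial in which $A$ is randomised with probability $1/2$, and let $Y^1$ and $Y^0$ be binary potential outcomes. Their joint law is not identified. Suppose that, as a sensitivity analysis, we fix their conditional odds ratio given $L$ at a value $\omega>0$. The target is $\psi=P(Y^1=1,Y^0=1)$, from which the probabilities of benefit and harm follow by subtraction.

Take $T_1=2AY$ and $T_0=2(1-A)Y$, so that $\mu=(p_1,p_0)\in(0,1)^2$. The cell probabilities $q_{ij}=P(Y^1=i,Y^0=j\mid L)$ are
\[
q_{11}=m,\qquad q_{10}=p_1-m,\qquad q_{01}=p_0-m,\qquad q_{00}=1-p_1-p_0+m.
\]
Here $m(\mu)$ is the admissible root of $q_{00}q_{11}=\omega q_{01}q_{10}$ \citep{plackett}. For $\omega\ne1$, it is not affine in $p_1$ when $p_0$ is held fixed. By Theorem \ref{th:exist}, no estimator is then doubly robust for the two outcome regressions.

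We instead use the two reference populations $Y^0=0$ and $Y^1=0$. Let $a=q_{10}/q_{00}$ be the odds of $Y^1=1$ in the first, and let $b=q_{01}/q_{00}$ be the odds of $Y^0=1$ in the second. These range freely over $(0,\infty)^2$, and
\[
\bV=\begin{pmatrix}q_{00}&q_{01}\\ q_{10}&q_{11}/\omega\end{pmatrix}
=q_{00}\begin{pmatrix}1&b\\ a&ab\end{pmatrix}.
\]
Hence \eqref{eq:eigen} holds with $x=(-a,1)^\top$ and $y=(-b,1)^\top$. The matrix $\bC$ has determinant $1/\omega-1$, so we are in case (ii) of Theorem \ref{th:two} whenever $\omega\neq1$. For working values $a^*(L)$ and $b^*(L)$, the estimator is the sample mean of
\[
\frac{a^*T_0+b^*T_1-a^*b^*(1-T_1-T_0)}{a^*b^*+a^*+b^*+1/\omega},
\]
and its bias is exactly
\[
-E\left\{\frac{q_{00}\,(a^*-a)(b^*-b)}{a^*b^*+a^*+b^*+1/\omega}\right\}.
\]
Although membership of the reference populations is only partly observed, the two working models can be fitted separately. Indeed, the law of total probability gives
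\[
E\left\{T_1-\frac{a}{1+a}(1-T_0)-\frac{\omega a}{1+\omega a}T_0\ \Big|\ L\right\}=0,
\]
which does not involve $b$. Exchanging $T_1$ and $T_0$ gives the corresponding restriction for $b$.

\section{Discussion}

We have characterised the averages of functions of conditional moments that admit doubly robust estimators, and the links that do so in partially linear models with a binary exposure. Two of the consequences can be checked before any nuisance parameter is chosen: the function must be algebraic, and its Hessian must have balanced signature. When the checks fail, consistent estimation has to rest on other assumptions, such as smoothness, or on one particular working model being correct. Appendix \ref{s:ratio} extends the results to ratios and other smooth functions of averages.

The results do not cover every semiparametric problem. Our nuisance parameters are pointwise functions of $\mu(L)$. This excludes parameters such as average derivatives, for which one nuisance parameter involves the density of $L$ \citep{rsr}. The necessary condition \eqref{eq:tangent} extends to function-valued nuisance parameters, as explained in Appendix \ref{s:banach}, but the finite matrix representation uses finitely many moments. For common values we have proved necessity in general, and sufficiency only for the models in Theorem \ref{th:link}. We have also not treated models that impose several restrictions at each value of $L$, such as \eqref{eq:glm} with a continuous exposure.

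Finally, \citet{dukes} obtain consistency in a union of four models. It would be interesting to know whether robustness of this higher order also forces an odds ratio structure.

\appendix

\section{Additional information}

\subsection{Smooth functions of averages}\label{s:ratio}

Let $m=(m_1,\dots,m_r)$ and $\chi=E[m\{\mu(L)\}]$. Let $h$ be continuously differentiable on an open set containing the convex hull $\mathcal X$ of $m(\D)$. To exclude redundant averages, suppose that the gradients of $h$ at the points of $\mathcal X$ span $\R^r$.

\begin{proposition}\label{prop:ratio}
Under Assumptions \ref{a:model} and \ref{a:local}, $h(\chi)$ is doubly robust for $(a,b)$ if and only if each component of $\chi$ is.
\end{proposition}

The proof is in Appendix \ref{p:ratio}.

\subsection{Function-valued nuisance parameters}\label{s:banach}

Suppose that $\mu$ is an affine map from $\mathcal Q$ onto an open subset of a Banach space, for example a conditional density. Let $m$, $a$ and $b$ be continuously Fr\'echet differentiable, with $a$ and $b$ taking values in Banach spaces. Replace the rank condition in Assumption \ref{a:local} by surjectivity of the derivative.

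The proof of necessity in Appendix \ref{p:exist} uses finite dimensionality only to solve \eqref{eq:tune}. A continuously differentiable map between Banach spaces is open at any point where its derivative is surjective \citep{graves}. Apply this to the map that sends $(\nu,\epsilon)$ to $\epsilon$ together with the left-hand sides of \eqref{eq:tune}. It yields solutions $\nu_\epsilon\to\mu^*$, and the rest of the proof is unchanged.

\section{Proofs}

\subsection{Proof of Theorem \ref{th:exist}}\label{p:exist}

\begin{proof}
If \eqref{eq:tangent} holds, then $\hat\psi_{OS}$ is unbiased for the average in $\mathcal M$. Its variance is $O(1/n)$ uniformly, because $m$ and $\nabla m$ are bounded on $\mathcal K$ and $E\|T\|^2\le B$.

Suppose now that the relevant condition fails. By symmetry, we may take points $\mu^*,\mu'\in\D$ with $a(\mu')=a(\mu^*)$ and $R(\mu^*,\mu')\ne0$. For a common value, they also satisfy $m(\mu')=m(\mu^*)$. We use the constant working function $\mu^*$.

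Consider the following equations in $\nu$:
\begin{equation}\label{eq:tune}
a(\nu)=a(\mu^*),\qquad b\{(1-\epsilon)\nu+\epsilon\mu'\}=b(\mu^*).
\end{equation}
For a common value, add the equation $m(\nu)=m(\mu^*)$. At $\epsilon=0$ the system is solved by $\nu=\mu^*$, and its Jacobian there has full row rank by Assumption \ref{a:local}. The implicit function theorem therefore gives solutions $\nu_\epsilon$ for small $\epsilon>0$, with $\nu_\epsilon\to\mu^*$. Put $\bar\nu_\epsilon=\nu_\epsilon+\epsilon(\mu'-\nu_\epsilon)$. Since $\nabla m$ is continuous,
\begin{align}
\Delta_\epsilon&\equiv(1-\epsilon)m(\nu_\epsilon)+\epsilon m(\mu')-m(\bar\nu_\epsilon)\nonumber\\
&=\epsilon\{m(\mu')-m(\nu_\epsilon)\}-\{m(\bar\nu_\epsilon)-m(\nu_\epsilon)\}
=-\epsilon R(\mu^*,\mu')+o(\epsilon).\label{eq:gap}
\end{align}
Fix $\epsilon\in(0,1)$ with $\Delta_\epsilon\ne0$, and set $\delta=|\Delta_\epsilon|/3$. Choose $Q_0,Q_1\in\mathcal Q$ with means $\nu_\epsilon$ and $\mu'$, and let $\bar Q=(1-\epsilon)Q_0+\epsilon Q_1\in\mathcal Q$.

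Under the law $\bar P$, let $W$ be independent of $L$ with distribution $\bar Q$. Then the working model for $b$ is correct, and $\psi(\bar P)=m(\bar\nu_\epsilon)$.

Next, partition the covariate space into $N$ cells of probability $1/N$, which is possible because the law of $L$ has no atoms. For $\xi\in\{0,1\}^N$, let $P_\xi$ give $W$ the conditional distribution $Q_{\xi_j}$ in cell $j$. Under each $P_\xi$ the working model for $a$ is correct, and
\[
\psi(P_\xi)=(1-\bar\xi)\,m(\nu_\epsilon)+\bar\xi\,m(\mu'),\qquad \bar\xi=N^{-1}\textstyle\sum_j\xi_j.
\]
For a common value, $m\{\mu(L)\}$ is constant under each of these laws, as required. They all belong to one union model $\mathcal M$, with $\mathcal K=\{\mu^*,\mu',\nu_\epsilon,\bar\nu_\epsilon\}$ and with $B$ not depending on $N$.

Draw the $\xi_j$ independently with $P(\xi_j=1)=\epsilon$. By the law of large numbers, $|\psi(P_\xi)-\psi(\bar P)|\ge2\delta$ with probability tending to one as $N\to\infty$. Given covariates $L_1,\dots,L_n$ that lie in distinct cells, the $W_i$ are independent with law $\bar Q$ under the mixture of the $P_\xi^n$. The total variation distance between this mixture and $\bar P^n$ is therefore at most $n^2/N$.

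Let $s$ be the supremum in the theorem, and consider the event $|\hat\psi_n-\psi(\bar P)|<\delta$. It has probability at least $1-s$ under $\bar P^n$. It has probability at most $s$ under each $P_\xi^n$ with $|\psi(P_\xi)-\psi(\bar P)|\ge2\delta$. Letting $N\to\infty$ with $n$ fixed gives $1-s\le s$.
\end{proof}

\subsection{Proof of Corollary \ref{cor:rate}}\label{p:rate}

\begin{proof}
(i) By Assumption \ref{a:local}, $(a,b)$ can be completed locally to a twice differentiable coordinate system $(a,b,e)$. Cover $\mathcal K$ by finitely many relatively compact charts of this kind. We can do so in such a way that, for some $\rho>0$, each $\mu\in\mathcal K$ lies in a chart containing all points whose $a$ and $b$ coordinates are each within $\rho$ of those of $\mu$ and whose $e$ coordinate is the same. In these charts, $F=R(\mu^*,\cdot)$ and its first two derivatives are bounded uniformly in $\mu^*\in\mathcal K$.

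Write $(a^*,b^*)$ for the nuisance values at $\mu^*$. If $\|a-a^*\|$ and $\|b-b^*\|$ are both below $\rho$, then \eqref{eq:tangent} gives
\[
F(a,b,e)=F(a,b,e)-F(a^*,b,e)-F(a,b^*,e)+F(a^*,b^*,e).
\]
This difference in differences is bounded by a constant times $\|a-a^*\|\,\|b-b^*\|$. If only $\|a-a^*\|$ is below $\rho$, then $F(a,b,e)=F(a,b,e)-F(a^*,b,e)$ is bounded by a constant times $\|a-a^*\|$. This suffices because $\|b-b^*\|\ge\rho$. The opposite case is symmetric. If neither distance is below $\rho$, boundedness of $F$ suffices.

(ii) Let $H$ be the Hessian of $m$ at $\mu^*$. Let $K_a$ and $K_b$ be the null spaces of the Jacobians of $a$ and $b$ at that point. Assumption \ref{a:local} implies
\begin{equation}\label{eq:span}
K_a+K_b=\R^k.
\end{equation}
Each $u\in K_a$ is the velocity at $\mu^*$ of a curve $\gamma$ along which $a$ is constant. Then $0=R\{\mu^*,\gamma(t)\}=-t^2u^\top Hu/2+o(t^2)$, so the quadratic form $H$ vanishes on $K_a$. It vanishes on $K_b$ for the same reason. Take a basis of $K_a$ and complete it with vectors from $K_b$. In this basis both diagonal blocks of $H$ are zero. Changing the signs of the added vectors turns $H$ into $-H$, and the claim follows from Sylvester's law of inertia.
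\end{proof}

\subsection{Proof of Theorem \ref{th:eigen}}\label{p:eigen}

\begin{proof}
Suppose that the representation holds. Fix $\mu^*$, with eigenvectors $x^*$ and $y^*$, and define the affine function
\[
\ell(\mu)=x^{*\top}\bM(\mu)y^*/(x^{*\top}\bC y^*).
\]
By \eqref{eq:eigen}, $\ell=m$ on the sets $\{a=a(\mu^*)\}$ and $\{b=b(\mu^*)\}$. By \eqref{eq:span}, $\ell$ and $m$ then have the same gradient at $\mu^*$. Hence $\ell(\mu)-m(\mu)=R(\mu^*,\mu)$, which proves \eqref{eq:tangent} and \eqref{eq:rayleigh}.

Conversely, suppose that \eqref{eq:tangent} holds. Put $z(\mu)=(1,\mu,m(\mu))\in\R^{k+2}$. For $a\in\mathcal A$, let $F_a$ be the linear span of the vectors $z(\mu)$ with $a(\mu)=a$. Define $G_b$ in the same way for $b\in\mathcal B$. Given $(a,b)$, Assumption \ref{a:global} provides a point $\mu^*$ with these nuisance values. The vector
\[
v=\big(m(\mu^*)-\nabla m(\mu^*)^\top\mu^*,\ \nabla m(\mu^*),\ -1\big)
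\]
satisfies $v^\top z(\mu)=R(\mu^*,\mu)$, so it is orthogonal to $F_a+G_b$. On the other hand, $F_a+G_b$ contains $z(\mu^*)$. It also contains the derivatives of $z$ at $\mu^*$ in the directions $K_a$ and $K_b$, and hence in all directions by \eqref{eq:span}. Its dimension is thus at least $k+1$, and so $F_a+G_b=v^\perp$. In particular, $v=v(a,b)$ does not depend on the choice of $\mu^*$.

Let $\Pi_a$ and $\Pi'_b$ be the orthogonal projections onto $F_a$ and $G_b$. The matrix $\Pi_a+\Pi'_b$ is positive semidefinite, and its null space is spanned by $v$. Its adjugate is therefore $c\,vv^\top$ for some $c=c(a,b)>0$, and the last column of the adjugate is $-cv$. The entries of an adjugate are polynomials in the entries of the matrix. Expanding them in the entries of $\Pi_a$ and $\Pi'_b$ gives a finite sum
\[
c(a,b)\,v(a,b)=\sum_{i,j}x_i(a)\,y_j(b)\,w_{ij},
\]
with constant vectors $w_{ij}\in\R^{k+2}$. By passing to bases, we may take the $x_i$ to be linearly independent functions on $\mathcal A$, and the $y_j$ to be linearly independent functions on $\mathcal B$. The vectors $x(a)$ then span their ambient space, as do the vectors $y(b)$.

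Define $S_{ij}=w_{ij}^\top(1,T,0)$, and let $-C_{ij}$ be the last coordinate of $w_{ij}$. Then $x(a)^\top\bC y(b)=c(a,b)>0$, and
\[
x(a)^\top\{\bM(\mu)-m(\mu)\bC\}\,y(b)=c(a,b)\,v(a,b)^\top z(\mu).
\]
When $a=a(\mu)$, the right-hand side vanishes for every $b$. Since the $y(b)$ span, this gives the first equation in \eqref{eq:eigen}. The second follows by symmetry.
\end{proof}

\subsection{Proof of Corollary \ref{cor:alg}}\label{p:alg}

\begin{proof}
By Assumption \ref{a:local}, the range of $(a,b)$ is open. It thus contains an open product set $\mathcal A_0\times\mathcal B_0$ around the nuisance values at the given point. The preceding proof applies with this set in place of $\mathcal A\times\mathcal B$. It gives \eqref{eq:eigen} on the open set $\D_0$ of points with nuisance values in $\mathcal A_0\times\mathcal B_0$.

Fix $\mu\in\D_0$, and let $r$ be the rank of $\bV=\bM(\mu)-m(\mu)\bC$. Choose bases in which $\bV$ consists of an $r\times r$ identity block bordered by zeros. There are left and right null vectors with $x^\top\bC y\neq0$, so the lower right block of $\bC$ has a non-zero entry $c$. The corresponding minor of order $r+1$ of $\bV-s\bC$ equals $-sc+O(s^2)$. Hence $\bV-s\bC$ has rank greater than $r$ for small $s\ne0$.

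In the original bases, it follows that some minor of $\bM(\mu)-t\bC$ vanishes at $t=m(\mu)$ but is not identically zero in $t$. We may therefore take $f(\mu,t)$ to be the product of all those minors that are non-zero polynomials in $(\mu,t)$.
\end{proof}

\subsection{Proof of Theorem \ref{th:two}}\label{p:two}

We begin with a lemma that is also used for Theorem \ref{th:link}.

\begin{lemma}\label{lem:or}
Let $\theta$, $a$ and $b$ be continuously differentiable real functions on an open convex set $\mathcal E\subseteq\R^d$, with linearly independent gradients. Let $\mathcal H$ be a level set of $\theta$. Suppose that the tangent hyperplane at each $z^*\in\mathcal H$ contains every $z\in\mathcal H$ for which $a(z)=a(z^*)$ or $b(z)=b(z^*)$. Let $I\times J$ be a product of open intervals contained in $(a,b)(\mathcal H)$, and let $\mathcal H_0$ be its preimage in $\mathcal H$.

Then either $\mathcal H_0$ lies in a hyperplane, or there are a $2\times2$ matrix $\bV(z)$ of linearly independent affine functions and non-zero vectors $x(a),y(b)\in\R^2$ with the following properties.
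\begin{enumerate}
\item[(a)] For $(a,b)\in I\times J$, the equation $x(a)^\top\bV(z)y(b)=0$ defines the tangent hyperplane at the points of $\mathcal H$ with values $(a,b)$.
\item[(b)] Distinct values of $a$ give linearly independent vectors $x(a)$, and likewise for $y(b)$.
\item[(c)] For $z\in\mathcal H_0$, we have $\bV(z)\neq0$, $x\{a(z)\}^\top\bV(z)=0$ and $\bV(z)y\{b(z)\}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $a\in I$ and $b\in J$, let $A_a$ and $B_b$ be the subsets of $\mathcal H$ on which the two functions take these values. They are submanifolds of codimension two, closed in $\mathcal E$, and every $A_a$ meets every $B_b$. Let $N_a$ and $N'_b$ be the spaces of affine functions that vanish on $A_a$ and on $B_b$. Each has dimension at most two.

At a point of $A_a\cap B_b$, the tangent spaces of $A_a$ and $B_b$ span that of $\mathcal H$. Hence $N_a\cap N'_b$ has dimension at most one. By hypothesis, it contains a non-zero function $v_{ab}$ that defines the tangent hyperplane.

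We will use the following fact. If $N_a$ has dimension two, then $A_a$ is the whole set of common zeros of $N_a$ in $\mathcal E$. Indeed, that set is convex and has the same dimension as $A_a$, so $A_a$ is a non-empty open and closed subset of it. The same holds for $B_b$.

\textit{The degenerate case.} Suppose that $v_{ab}$ and $v_{ab'}$ are proportional for some $a$ and some $b\ne b'$. Then $v=v_{ab}$ vanishes on both $B_b$ and $B_{b'}$. Take any $a'\in I$. If $v_{a'b}$ were not proportional to $v$, the two functions would span $N'_b$. Both vanish on $A_{a'}\cap B_{b'}$, so this non-empty set would lie in $B_b$, which is impossible. Thus $v$ vanishes on every $A_{a'}$, and $\mathcal H_0$ lies in a hyperplane. The same conclusion follows with the roles of $a$ and $b$ exchanged.

From now on we may therefore assume that $\{v_{ab},v_{ab'}\}$ is a basis of $N_a$ whenever $b\ne b'$, and that $\{v_{ab},v_{a'b}\}$ is a basis of $N'_b$ whenever $a\neq a'$. It follows that
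\begin{equation}\label{eq:nonzero}
v_{ab}(z)\ne0\quad\text{for }z\in A_{a'}\cap B_{b'},\quad a'\ne a,\quad b'\ne b.
\end{equation}
Otherwise $z$ would be a common zero of $v_{ab}$ and $v_{ab'}$, and so would lie in $A_a$.

\textit{Reference levels.} Fix $a_0\ne a_1$ in $I$ and $b_0\neq b_1$ in $J$, and put $V_{ij}=v_{a_ib_j}$. At a point of $A_{a_{1-i}}\cap B_{b_{1-j}}$, the function $V_{ij}$ is non-zero by \eqref{eq:nonzero}, while the other three vanish. The four functions are therefore linearly independent.

For any $(a,b)$, we can write
\[
v_{ab}=\lambda_0v_{ab_0}+\lambda_1v_{ab_1},\qquad
v_{ab_j}=\xi_{0j}(a)V_{0j}+\xi_{1j}(a)V_{1j}.
\]
Hence $v_{ab}=\sum_{i,j}c_{ij}V_{ij}$ with $c_{ij}=\lambda_j\xi_{ij}(a)$. Expanding in the opposite order gives $c_{ij}=\lambda'_i\zeta_{ij}(b)$ for the same, unique, coefficients. If neither $a$ nor $b$ is a reference level, then all of these factors are non-zero, by the pairwise independence noted above. In that case
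\[
\frac{c_{00}c_{11}}{c_{01}c_{10}}
=\frac{\xi_{00}(a)\xi_{11}(a)}{\xi_{01}(a)\xi_{10}(a)}
=\frac{\zeta_{00}(b)\zeta_{11}(b)}{\zeta_{01}(b)\zeta_{10}(b)}.
\]
This odds ratio is free of $b$ and free of $a$, so it is a non-zero constant. After multiplying $V_{11}$ by that constant, we may suppose that it equals one.

The two columns of $\xi(a)$ are now proportional. This is also true when $a=a_i$, since only row $i$ is then non-zero. Let $x(a)$ be column 0 of $\xi(a)$. Similarly, the rows of $\zeta(b)$ are proportional, and we let $y(b)$ be row 0. Every column of $(c_{ij})$ is a multiple of $x(a)$, and every row is a multiple of $y(b)$. So $(c_{ij})$ is a non-zero multiple of $x(a)y(b)^\top$, which proves (a).

Property (b) follows from the independence of $v_{ab_0}$ and $v_{a'b_0}$, and that of $v_{a_0b}$ and $v_{a_0b'}$. For $z\in\mathcal H_0$, the product $x\{a(z)\}^\top\bV(z)y(b)$ vanishes at both $b=b_0$ and $b=b_1$. Hence $x\{a(z)\}^\top\bV(z)=0$, and the other null vector is obtained in the same way. Finally, $\bV(z)\neq0$ by \eqref{eq:nonzero}.
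\end{proof}

\begin{proof}[Proof of Theorem \ref{th:two}]
Sufficiency is part of Theorem \ref{th:eigen}. For necessity, apply Lemma \ref{lem:or} with $\mathcal E=\D\times\R$ and $z=(\mu,t)$, taking $\mathcal H$ to be the zero set of $\theta=m(\mu)-t$. Its hypothesis is \eqref{eq:tangent}. The sets $\mathcal A$ and $\mathcal B$ are open intervals, so we may take $\mathcal H_0=\mathcal H$. This graph does not lie in a hyperplane, because $m$ is not affine.

Write $\bV(\mu,t)=\bM(\mu)-t\bC$. The equation of a tangent hyperplane to a graph has a non-zero coefficient of $t$. Thus (a) gives $x(a)^\top\bC y(b)\neq0$, and (c) gives \eqref{eq:eigen}. By (b), the directions of $x$ and $y$ determine $a$ and $b$. Invertible row and column operations preserve these properties, and they reduce $\bC$ to $\mathrm{diag}(1,0)$ or to the identity.

If $\bC=\mathrm{diag}(1,0)$, the first coordinates of $x$ and $y$ are non-zero. We may write $x=(1,\tilde a)^\top$ and $y=(1,\tilde b)^\top$. Then \eqref{eq:eigen} gives
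\[
M_{01}=-\tilde aM_{11},\qquad M_{10}=-\tilde bM_{11},\qquad M_{00}-m=\tilde a\tilde bM_{11}.
\]
Since $\bV\ne0$ on $\mathcal H$, the entry $M_{11}$ cannot vanish. This is case (i).

If $\bC$ is the identity, then $m$ is an eigenvalue of $\bM$, which gives the formula in case (ii). The entries of $\bV(\mu,t)$ are linearly independent affine functions. The homogenisation of $\det\bV(\mu,t)$ is therefore a quadratic form of rank four, and so this polynomial is irreducible. It is monic and quadratic in $t$. By Gauss's lemma, it has no root that is a rational function of $\mu$. Hence $m$ is not rational, and the two cases are exclusive.
\end{proof}

\subsection{Proof of Theorem \ref{th:link}}\label{p:link}

\begin{proof}
\textit{Necessity.} Here $k=3$, so Assumption \ref{a:local} forces $a$ and $b$ to be real-valued. Fix $\beta\in\R$ and put $F(s)=\Phi\{\Phi^{-1}(s)+\beta\}$. The level set $\{m=\beta\}$ is parametrised by $(\pi,s)$, with $p_0=s$ and $p_1=F(s)$.

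By Theorem \ref{th:exist}, this level set satisfies the hypothesis of Lemma \ref{lem:or} with $\theta=m$. Near any of its points, it therefore lies in a hyperplane or in the set $\{\det\bV=0\}$. In either case it is locally contained in the zero set of a non-zero polynomial in $\mu$ of degree at most two.

Put $u=\pi(1,p_1)$ and $w=(1-\pi)(1,p_0)$. The first coordinates of these vectors sum to one. The polynomial can thus be written as a non-zero quadratic form $G_1(u)+G(u,w)+G_0(w)$, where $G$ is bilinear. For all $(\pi,s)$ in an open rectangle,
\[
\pi^2G_1\{(1,F(s))\}+\pi(1-\pi)\,G\{(1,F(s)),(1,s)\}+(1-\pi)^2G_0\{(1,s)\}=0.
\]
The three functions of $\pi$ are linearly independent, so each coefficient vanishes. Since $s$ and $F(s)$ range over intervals, we obtain $G_0=G_1=0$. Hence $G\neq0$, and
\[
(c_0+c_1s)F(s)=c_2+c_3s
\]
for constants that are not all zero. As $F$ is strictly increasing, it is locally a non-degenerate fractional linear function.

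The Schwarzian derivative $\mathcal S\Phi=\Phi'''/\Phi'-\tfrac32(\Phi''/\Phi')^2$ is unchanged when a fractional linear function is applied to $\Phi$. From $\Phi(\eta+\beta)=F\{\Phi(\eta)\}$, we conclude that $\mathcal S\Phi(\eta+\beta)=\mathcal S\Phi(\eta)$ for all $\eta$ and $\beta$. So $\mathcal S\Phi$ is constant.

The positive function $\varphi=(\Phi')^{-1/2}$ satisfies $\varphi''=-\tfrac12(\mathcal S\Phi)\varphi$. Thus $\varphi''=\kappa\varphi$ on $\R$ for a constant $\kappa$. If $\kappa<0$, then $\varphi$ has a zero, which is impossible. If $\kappa=0$, then positivity makes $\varphi$ constant, and $\Phi$ is affine. If $\kappa>0$, then
\[
\varphi(\eta)=\gamma_1e^{\sqrt\kappa\,\eta}+\gamma_2e^{-\sqrt\kappa\,\eta},\qquad\gamma_1,\gamma_2\ge0.
\]
Integrating $\Phi'=\varphi^{-2}$ gives an exponential function when one coefficient is zero, and a logistic function otherwise, up to location and scale.

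\textit{Sufficiency.} After rescaling $\psi$ and applying an affine transformation to $Y$, we may suppose that $\Phi=\Phi_0$. For the identity, log and logit links respectively, put
\[
(H,Z)=(Y-\psi A,\ 1),\qquad(Ye^{-\psi A},\ 1),\qquad(Ye^{-\psi A},\ 1-Y).
\]
Let $a$ be $p_0$ in the first two cases and $p_0/(1-p_0)$ in the third. Let $b=E(AZ\mid L)/E(Z\mid L)$. The pair $(m,a)$ is a smooth reparametrisation of $(p_0,p_1)$, and $b$ has a positive derivative in $\pi$. So Assumption \ref{a:local} holds.

At the true $\psi$ we have $E(H-aZ\mid A,L)=0$. The function $U=(A-b^*)(H-a^*Z)$ therefore satisfies
\[
E(U\mid L)=E(Z\mid L)\,(a-a^*)(b-b^*),
\]
which is zero in the union model. Moreover, $U$ is affine in $\psi$ in the first case, and affine in $e^{-\psi}$ in the other two. Its slope has mean $-E\{\pi(1-b^*)\}$ or $E\{\pi p_1(1-b^*)\}$, which is bounded away from zero over $\mathcal M$. The slope and intercept have uniformly bounded variances, and $\psi$ ranges over a bounded set. The solution of $\sum_iU_i=0$ is thus uniformly consistent.
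\end{proof}

\subsection{Proof of Proposition \ref{prop:ratio}}\label{p:ratio}

\begin{proof}
In any union model, $\chi$ lies in a compact subset of $\mathcal X$. Sufficiency then follows from the uniform continuity of $h$ near that set.

Conversely, suppose that some component of $\chi$ is not doubly robust. By Theorem \ref{th:exist}, the vector $R(\mu^*,\mu')$ is non-zero for some pair with equal values of $a$ or of $b$. Choose $\chi_0\in\mathcal X$ with $\nabla h(\chi_0)^\top R(\mu^*,\mu')\ne0$. By \eqref{eq:gap}, we can fix $\epsilon$ with $\nabla h(\chi_0)^\top\Delta_\epsilon\neq0$.

Carry out the construction of Appendix \ref{p:exist} on a set of covariate values of probability $\tau$. On the complement, use the same conditional laws under $\bar P$ and every $P_\xi$, and make both working models correct. There we take $\mu(L)$ to be a step function for which $m\{\mu(L)\}$ averages to $\chi_0$. As $N\to\infty$, the values of $h(\chi)$ under $P_\xi$ and $\bar P$ differ, in probability, by
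\[
h\big[(1-\tau)\chi_0+\tau\{m(\bar\nu_\epsilon)+\Delta_\epsilon\}\big]-h\big[(1-\tau)\chi_0+\tau m(\bar\nu_\epsilon)\big]
=\tau\,\nabla h(\chi_0)^\top\Delta_\epsilon+o(\tau).
\]
This is non-zero for small $\tau$. The total variation bound is unchanged, so no uniformly consistent estimator exists.
\end{proof}

\end{document}
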